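# The Bando–Kasue–Nakajima conjecture for Hermitian metrics and for circle actions free at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bando–Kasue–Nakajima conjecture for two classes of Ricci-flat ALE four-manifolds, with no assumption on the interior topology. The first class consists of those with an isometric circle action that is free near infinity. We show that these are Gibbons–Hawking spaces, and that the only additional ALF examples are Schwarzschild and Taub-bolt. The second class consists of all Hermitian metrics, with arbitrary group at infinity. This settles a conjecture of M. Li and completes the classification of Hermitian non-Kähler gravitational instantons.

## 1. Introduction

All manifolds are connected. We write $v=O_\infty(r^{-\beta})$ if $\partial^kv=O(r^{-\beta-k})$ for all $k\ge0$.

A complete four-manifold $(M,g)$ is *ALE* if, outside a compact set, it is $(\mathbb R^4\setminus\text{ball})/\Gamma$ with $g=\delta+O_\infty(r^{-\tau})$. Here $\tau>0$, and $\Gamma\subset SO(4)$ is finite and acts freely on $S^3$. Every complete Ricci-flat four-manifold of Euclidean volume growth is ALE with $\tau=4$ [BKN, CN], and we always use such coordinates.

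Bando, Kasue and Nakajima conjectured that every Ricci-flat ALE four-manifold has $W^+\equiv0$ or $W^-\equiv0$. The best previous results are the following.

* **Topological hypotheses.** The conjecture holds if $\Gamma\subset SU(2)$ and $M$ is spin, compatibly with the end [Na]. It also holds on resolutions of $\mathbb C^2/\Gamma$ [LV].
* **Compatible structures.** Ghosh [Gh], whose paper is our starting point, proved it for almost Kähler metrics. Li [L1] proved it for Hermitian metrics whose structure group at infinity lies in $SU(2)$, and conjectured that this restriction is unnecessary. Araneda and Lucietti [AL] treated toric Hermitian metrics.
* **Torus symmetry.** For metrics with an isometric $T^2$-action, Li and Sun [LS2] proved it when $M$ is spin or $\Gamma=\mathbb Z_2$. Andersson, Dahl and Nilsson [ADN] proved it when $\Gamma\subset SU(2)$.

Our first theorem needs only one Killing field. For an isometric circle action with generator $K$, write
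$$\lambda=|K|^2,\qquad \theta=K^\flat/\lambda,\qquad g=\lambda\,\theta^2+\lambda^{-1}\gamma ,\tag{1}$$
where $\gamma$ is a metric on the orbit space. We call $M$ *$S^1$-ALF* if, outside a compact set, the action makes $M$ a principal bundle over $\mathbb R^3\setminus\text{ball}$, and for some $\tau>0$
$$\lambda-1=O_\infty(R^{-\tau}),\qquad \gamma-\delta=O_\infty(R^{-\tau}),\qquad d\theta=O_\infty(R^{-1-\tau}).$$
Here $R$ is the radius in $\mathbb R^3$.

**Theorem A.** *Let $(M,g)$ be a complete, non-flat, Ricci-flat four-manifold with an effective isometric circle action.*

1. *If $M$ is ALE and the action is free outside a compact set, then $(M,g)$ is a multi-Eguchi–Hanson space. In particular it is hyperkähler.*
2. *If $M$ is $S^1$-ALF, then $(M,g)$ is a multi-Taub–NUT space, the Riemannian Schwarzschild space, or the Taub-bolt space.*

Nothing is assumed about the interior topology, the fixed points or the finite isotropy groups.

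Part 1 contains the main theorem of [ADN]. Indeed, if $M$ is toric and $\Gamma\subset SU(2)$, then $\Gamma$ lies in a Hopf circle of the torus at infinity, and that circle induces a free action on $S^3/\Gamma$.

Part 2 was proved by Mars and Simon [MS] when there are no isolated fixed points and the orbit space is a manifold. Uniqueness theorems that allow isolated fixed points but prescribe the topology of $M$ are proved in [AADNS]. Part 2 fails if exceptional orbits may reach infinity, as the Kerr, Chen–Teo and Li–Sun [LS1] metrics show.

Our second theorem assumes no symmetry and allows any $\Gamma$.

**Theorem B.** *Let $(M,g)$ be an oriented Ricci-flat ALE four-manifold. Suppose that $W^+$ has a repeated eigenvalue at every point of some nonempty open set. Then either $W^+\equiv0$, or the universal cover of $M$ is the Eguchi–Hanson space with reversed orientation.*

By the Riemannian Goldberg–Sachs theorem [AG], every Hermitian Ricci-flat metric satisfies the hypothesis on $W^+$. So Theorem B proves Li's conjecture. Building on [BG], Li [L2] classified the Hermitian examples of non-Euclidean volume growth. Together these results give the full list.

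**Corollary C.** *A complete noncompact Ricci-flat Hermitian four-manifold with $\int|Rm|^2<\infty$ and $W^+\not\equiv0$ is Kerr (including Schwarzschild), Chen–Teo, Taub-bolt, reversed Taub–NUT, or reversed Eguchi–Hanson.*

We also note that Ghosh's theorem needs no asymptotic hypothesis.

**Proposition D.** *Every complete Ricci-flat almost Kähler four-manifold is Kähler.*

We do not prove the Bando–Kasue–Nakajima conjecture in full.

**Methods.** For Theorem A we start from the conformal doubling of Bunting and Masood-ul-Alam [BM], adapted to instantons in [MS]. Our orbit space has cone singularities along curves, as well as vertices whose links can be bad orbifolds. We handle both with the level-set method of Stern [St] and Bray–Kazaras–Khuri–Stern [BKKS], and we replace the double by a simply connected gluing. For Theorem B we combine localization with the Einstein equation at the fixed points. This yields a Diophantine equation with no admissible solution.

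## 2. Preliminaries

**Lemma 1.** *Let $M$ be non-flat, Ricci-flat, and ALE or $S^1$-ALF, with end $E$. Then $\pi_1(E)\to\pi_1(M)$ is onto. In particular $M$ is orientable.*

*Proof.* Otherwise the covering associated with the image contains an isometric copy of $E$ and has at least one other end. By the Cheeger–Gromoll theorem it is the product of a line and a Ricci-flat three-manifold, hence flat. ∎

**Lemma 2.** *Let $M$ be non-flat, Ricci-flat and ALE.*

(a) *On the cover of the end, each Killing field has the form $K=A_Kx+O_\infty(r^{-3})$, where $A_K\in\mathfrak{so}(4)$ commutes with $\Gamma$. The linear map $K\mapsto A_K$ is injective and takes commuting fields to commuting matrices.*

(b) *If the flow of $K$ is $2\pi$-periodic, then $e^{2\pi A_K}\in\Gamma$, and the ALE coordinates can be chosen so that $K=A_Kx$.*

(c) *If $A_K=cI$ with $c>0$ and $I^2=-1$, then the flow of $K$ is periodic.*

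*Proof.* (a) The identity $\nabla^2K=Rm*K$ gives $|\partial^2K|\le Cr^{-5}(|\partial K|+|K|/r)$. By Gronwall's inequality along rays, $\max(|\partial K|,|K|/r)$ is bounded. Integrating twice gives $K=Ax+b+O_\infty(r^{-3})$, with $A$ skew.

By Bishop–Gromov, $\Gamma\ne1$. So $\Gamma$-invariance forces $b=0$. If also $A=0$, then $|K|^2$ is subharmonic and tends to zero, so $K=0$. The remaining assertions follow from the expansion.

(b) For bounded $t$ the lifted flow is $\phi_t(x)=e^{tA}x+O_\infty(r^{-3})$. The map $\phi_{2\pi}$ is a deck transformation, so it equals $e^{2\pi A}$. With $T=2\pi|\Gamma|$, the map
$$\frac1T\int_0^Te^{-tA}\phi_t(x)\,dt=x+O_\infty(r^{-3})$$
is a $\Gamma$-equivariant change of coordinates that linearizes the flow.

(c) By (a), $|K|^2$ is proper. It is invariant under the flow, so the closure of the flow in the isometry group is a torus, with Lie algebra $\mathfrak t$. By (a) and (b), $Y\mapsto A_Y$ embeds $\mathfrak t$ in a Cartan subalgebra of $\mathfrak{so}(4)$ and is defined over $\mathbb Q$. Since $I$ is a rational vector, so is $K/c$. ∎

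## 3. Zero-mass rigidity for singular three-manifolds

A *puncture* of a Riemannian three-orbifold $(N,h)$ is an end $(0,1]\times L$ with the following properties:

* $L$ is a closed connected two-orbifold;
* $h$ is uniformly equivalent to a cone metric $h_c=dr^2+r^2h_L$;
* $|\nabla_c^kh|\le C_kr^{-k}$ for all $k$.

**Proposition 3.** *Let $(N,h)$ be a Riemannian three-orbifold whose singular set consists of interior curves with cyclic rotation isotropy. Assume that:*

* *the underlying manifold is simply connected;*
* *$\partial N$ is compact, possibly empty, and its second fundamental form $\mathrm{II}$ for the outward normal is nonnegative;*
* *outside a compact set, $N$ consists of finitely many punctures and one smooth end $\mathbb R^3\setminus\text{ball}$ on which $h=\delta+O_\infty(R^{-7/4})$;*
* *the scalar curvature $S$ is nonnegative.*

*Then $N$ has no singular points, and there is a local isometry $N\to\mathbb R^3$.*

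*Proof.* **A harmonic coordinate.** Let $f_0$ be supported in the Euclidean end and equal to $x_1$ far out. Then $R\,\Delta f_0\in L^2$.

Remove $\{r<\epsilon\}$ from each puncture. Hardy's inequality on the Euclidean end and the Riesz theorem give a harmonic function $f_0+v_\epsilon$ on what remains, with Neumann boundary condition. The norms $\|\nabla v_\epsilon\|_{L^2}$, and $\|v_\epsilon/R\|_{L^2}$ on the end, are bounded independently of $\epsilon$.

A subsequence therefore converges locally smoothly to a harmonic function $f$ on $N$, with Neumann condition on $\partial N$. The barrier $R^{-3/4}$ and Schauder estimates give
$$f=x_1+O_\infty(R^{-3/4}).$$

The maximum principle for the approximations passes to the limit and gives:

$(*)$ In a puncture, the values of $f$ on $\{r\le r_0\}$ lie between its minimum and maximum on $\{r=r_0\}$.

Harnack's inequality holds on the annuli $\{r_0/4<r<r_0\}$ with a constant independent of $r_0$. Together with $(*)$, it shows that the oscillation of $f$ on $\{r\le r_0\}$ decreases by a fixed factor when $r_0$ is halved. Hence $f$ has a limit at each puncture, and for some $\alpha>0$
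$$|\nabla f|\le Cr^{\alpha-1}.\tag{2}$$
In particular $|Rm|\,|\nabla f|\le Cr^{\alpha-3}$ is integrable there.

**Level sets.** Use $(f,x_2,x_3)$ as coordinates on the Euclidean end. The decay rate of $h$ is unchanged. For large $\ell$, let $C_\ell\subset N$ be the region inside the cylinder $\{|f|\le\ell,\ x_2^2+x_3^2\le\ell^2\}$.

Almost every $t\in(-\ell,\ell)$ is a regular value of $f$ and differs from the limits at the punctures. For such $t$, the set $\Sigma_t=\{f=t\}\cap C_\ell$ is a compact two-orbifold with cone points. It meets $\partial N$ orthogonally and meets the cylinder in one circle.

We claim that $\Sigma_t$ is connected. A component missing that circle would separate $N$, because $N$ is simply connected. On the side not containing the Euclidean end, the maximum principle, the Neumann condition and $(*)$ would give $f\equiv t$. This contradicts regularity of $t$.

It follows that $\chi_{\rm orb}(\Sigma_t)\le\chi(|\Sigma_t|)\le1$. The geodesic curvature of $\partial\Sigma_t$ is nonnegative along $\partial N$, and its integral over the outer circle is $2\pi+O(\ell^{-7/4})$. By Gauss–Bonnet, the Gauss curvature $\mathcal K$ of $\Sigma_t$ satisfies
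$$\int_{\Sigma_t}\mathcal K\le C\ell^{-7/4}.\tag{3}$$

**The Bochner formula.** Put $B=\Delta|\nabla f|$ where $\nabla f\neq0$. Integrals below are taken over this set. The Bochner and Gauss equations give Stern's identity
$$2B=\frac{|\nabla^2f|^2}{|\nabla f|}+(S-2\mathcal K)|\nabla f|.\tag{4}$$
The Bochner formula and the refined Kato inequality $|\nabla|\nabla f||^2\le\frac23|\nabla^2f|^2$ give
$$B\ge\frac{|\nabla^2f|^2}{3|\nabla f|}-|Ric|\,|\nabla f|.\tag{5}$$

Let $w_\delta=(|\nabla f|^2+\delta)^{1/2}$. Then $\Delta w_\delta\ge-|Ric|\,|\nabla f|$ everywhere, and $\Delta w_\delta\to B$ where $\nabla f\ne0$. The outward derivative of $w_\delta$ on $\partial N$ is $-\mathrm{II}(\nabla f,\nabla f)/w_\delta\le0$. Its flux through the cylinder is $O(\ell^{-3/4})$.

Integrate $\Delta w_\delta$ against a cutoff $\eta$ that vanishes for $r\le\epsilon$ in the punctures, equals $1$ outside $\{r\le2\epsilon\}$, and has $|\Delta\eta|\le C\epsilon^{-2}$. By (2), $\int|\nabla f|\,|\Delta\eta|\le C\epsilon^\alpha$. Letting $\delta\to0$ and then $\epsilon\to0$, Fatou's lemma gives
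$$\int_{C_\ell}B\le C\ell^{-3/4}.$$

By (5), $|\nabla^2f|^2/|\nabla f|$ is integrable on $C_\ell$. By (4), so is $\mathcal K|\nabla f|$. The coarea formula, (3) and (4) now give
$$\int_{C_\ell}\Big(\frac{|\nabla^2f|^2}{|\nabla f|}+S|\nabla f|\Big)\le C\ell^{-3/4}.$$
Letting $\ell\to\infty$ shows that $\nabla f$ is parallel.

The same construction applies to $x_2$ and $x_3$. The three gradients are parallel and asymptotically orthonormal, hence orthonormal. An isotropy group fixes this frame, so it is trivial. ∎

## 4. Proof of Theorem A

Set $\varepsilon=0$ in the ALE case and $\varepsilon=1$ in the ALF case.

### Step 1. The ALE end

By Lemma 2 we may assume that $K=Ax$, with period $2\pi$ on $M$. Suppose $e^{tA}x=\zeta x$ for some $x\neq0$ and $\zeta\in\Gamma$. Freeness gives $t\in2\pi\mathbb Z$, so $e^{tA}\in\Gamma$, and therefore $e^{tA}=\zeta$.

Taking $\zeta=1$ shows that the two rotation speeds of $A$ agree up to sign. Thus $A=cI$, with $c>0$ and $I^2=-1$. Every element of $\Gamma$ commutes with $I$ and so has a complex eigenvector. Hence $\Gamma\subset\{e^{tI}\}$.

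The end is therefore a principal circle bundle over $\mathbb R^3\setminus\text{ball}$. For the flat metric, $\gamma$ is Euclidean with radius $R=cr^2/2$. For $g$ we obtain
$$\gamma=\delta+O_\infty(R^{-2}),\qquad \lambda=2cR\,\big(1+O_\infty(R^{-2})\big).$$
We orient $M$ so that $I$ is self-dual.

### Step 2. Potentials

In both cases write $dK^\flat=F^++F^-$. Since $Ric=0$, the forms $F^\pm$ are closed. They are invariant, so $\iota_KF^\pm$ are closed too. By Lemma 1, $\pi_1(M)$ is generated by an orbit, and $\iota_KF^\pm$ vanish on orbits.

Hence there are smooth invariant functions $\mu,\nu$ on $M$ with
$$d\mu=-\iota_KF^+,\qquad d\nu=\iota_KF^-,\qquad \lambda=\mu-\nu .$$
The standard reduction of the Einstein equations along a Killing field [GH, MS] reads
$$\Delta_\gamma\mu=\frac{2|d\mu|_\gamma^2}{\mu-\nu},\qquad \Delta_\gamma\nu=-\frac{2|d\nu|_\gamma^2}{\mu-\nu},\qquad Ric_\gamma=-\frac{2\,d\mu\,d\nu}{(\mu-\nu)^2},\tag{6}$$
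$$d\theta=\pm\lambda^{-2}*_\gamma d(\mu+\nu).\tag{7}$$
Here $d\mu\,d\nu$ is the symmetric product. On all of $M$ we have
$$\Delta_g\mu=|F^+|^2,\qquad\Delta_g\nu=-|F^-|^2.\tag{8}$$

In the ALE case $F^-=O_\infty(r^{-4})$. After adding a common constant to $\mu$ and $\nu$, we get $\nu=O_\infty(R^{-1})$ and $\mu\to\infty$. In the ALF case $F^\pm=O_\infty(R^{-1-\tau})$, and we normalize so that $\nu\to0$ and $\mu\to1$.

The action has a fixed point. Otherwise, by (6), both $\mu$ and $\nu$ obey the strong maximum and minimum principles on $M$. In the ALE case this is impossible, since $\mu$ attains its minimum. In the ALF case it makes $\mu$ and $\nu$ constant, so $K$ is parallel and $g$ is flat. The orbits are thus contractible, and **$M$ is simply connected**.

Suppose that $F^-\equiv0$. Then $\nabla^2K=Rm*K$ gives $\iota_KW^-=0$, so $W^-=0$ and $M$ is hyperkähler. Since $\nabla K$ is self-dual, $K$ preserves the parallel anti-self-dual forms. By Bielawski's theorem [Bi], a complete simply connected hyperkähler four-manifold of finite topological type with a tri-Hamiltonian circle action is flat, multi-Eguchi–Hanson or multi-Taub–NUT. This gives the theorem in this case, and the case $F^+\equiv0$ is the same.

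From now on we assume that $\mu$ and $\nu$ are nonconstant. By (8) and the strong maximum principle,
$$0<\nu\le\mu,\qquad 1-\varepsilon\mu>0\qquad\text{on }M.\tag{9}$$

### Step 3. Asymptotics

We claim that, in suitable coordinates,
$$\gamma=\delta+O_\infty(R^{-7/4}),\tag{10}$$
and that $\nu$ is $O_\infty(R^{-1})$ and at least $c'/R$ for some $c'>0$. In the ALF case the same bounds hold for $1-\mu$.

In the ALE case the upper bounds are already known. In the ALF case we use the following standard fact about the flat Laplacian (see [Ba]). Suppose $v=O_\infty(R^{-\beta})$ and $\Delta_0v=O_\infty(R^{-2-\beta'})$, with $0<\beta<\beta'<2$ and $\beta'\neq1$. Then $v=a/R+O_\infty(R^{-\beta'})$ for a constant $a$.

Iterating this fact in (6) gives $\nu,\,1-\mu=O_\infty(R^{-1})$. Hence $Ric_\gamma=O_\infty(R^{-4})$. In harmonic coordinates on the end [Ba], the same iteration gives
$$\gamma_{ij}=\delta_{ij}+a_{ij}/R+O_\infty(R^{-1-\beta})$$
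for some $\beta>0$. The harmonic gauge condition forces $a_{ij}=\frac12a_{kk}\delta_{ij}$, so $a_{ij}=0$. One more iteration gives (10).

For the lower bounds, note that $\nu$, and $1-\mu$ in the ALF case, are positive and $\gamma$-superharmonic. Compare them with $R^{-1}+R^{-3/2}$, which is $\gamma$-subharmonic for large $R$.

### Step 4. Two metrics of nonnegative scalar curvature

Put
$$p=\frac{\mu}{1-\varepsilon\mu},\qquad q=\frac{\nu}{1-\varepsilon\nu}.$$
Substitution shows that $(p,q)$ satisfies (6) in place of $(\mu,\nu)$. Away from the fixed points $0<q<p$, so we can define $U>0$ and $\vartheta$ by
$$p=e^{2\vartheta}\coth U,\qquad q=e^{2\vartheta}\tanh U .$$
Then
$$d\log p=2\,d\vartheta-\frac{2\,dU}{\sinh2U},\qquad d\log q=2\,d\vartheta+\frac{2\,dU}{\sinh2U}.$$
The first two equations in (6) become
$$\Delta_\gamma\log p=\cosh2U\,|d\log p|^2,\qquad \Delta_\gamma\log q=-\cosh2U\,|d\log q|^2 .$$
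Subtracting these, and taking the trace of the third equation in (6), we obtain
$$\Delta_\gamma U=-2\sinh2U\cosh2U\,|d\vartheta|^2,\qquad S_\gamma=2|dU|^2-2\sinh^22U\,|d\vartheta|^2 .$$

Let $\phi_+=\cosh(U/2)$, $\phi_-=\sinh(U/2)$ and $h_\pm=\phi_\pm^4\gamma$. In the formula $\phi_\pm^5S_{h_\pm}=S_\gamma\phi_\pm-8\Delta_\gamma\phi_\pm$, the $|dU|^2$ terms cancel because $\phi_\pm''=\phi_\pm/4$. What remains is
$$\phi_\pm^4\,S_{h_\pm}=2\sinh2U\cosh2U\,\Big(4\big(\tanh\tfrac U2\big)^{\pm1}-\tanh2U\Big)\,|d\vartheta|_\gamma^2 .\tag{11}$$
The bracket is strictly positive, since $\tanh$ is strictly concave on $[0,\infty)$. So $S_{h_\pm}\geq0$.

### Step 5. Gluing

The fixed set consists of finitely many points and closed surfaces $B_1,\dots,B_k$, with $k\ge0$. Let $Q$ be the orbit space with the isolated fixed points removed. It is an orbifold with boundary $\bigcup B_j$, and its singular curves are interior with cyclic rotation isotropy.

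The space $M/S^1$ is a topological three-manifold with boundary, and it is simply connected because $M$ is. Removing finitely many interior points preserves this. So the underlying manifold of $Q$ is simply connected.

Let $g_Q=\gamma/\lambda$ be the quotient metric and let $V=|K|$. We have
$$\sinh^2U=\frac{\nu(1-\varepsilon\mu)}{\lambda},\qquad\cosh^2U=\frac{\mu(1-\varepsilon\nu)}{\lambda}.$$
By (9), the function
$$\Omega=Ve^U=\sqrt{\mu(1-\varepsilon\nu)}+\sqrt{\nu(1-\varepsilon\mu)}$$
is smooth and positive on all of $M$, including the fixed set. In terms of it,
$$h_\pm=\tfrac1{16}\,\Omega^2\,(1\pm V/\Omega)^4\,g_Q .\tag{12}$$

We now check the behaviour of $h_\pm$ in three regions.

* **At infinity.** By Step 3, $U=O_\infty(R^{-1})$ and $U\ge c''/R$ for some $c''>0$. Thus $h_+=\delta+O_\infty(R^{-7/4})$. For $h_-$ this end is a puncture, with $r=1/R$ and $L=S^2$.

* **At an isolated fixed point.** Use normal coordinates, in which the action is linear. There $V$ is comparable to $r$ and $|\partial^jV|\le C_jr^{1-j}$. By (12), both metrics have a puncture with $L=S^3/S^1$.

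* **At $B_j$.** Let $\rho$ be the distance to $B_j$. Then $g_Q=d\rho^2+g_\rho$. Both $g_\rho$ and $\Omega$ extend smoothly as even functions of $\rho$, while $V$ extends smoothly as an odd function with $\partial_\rho V>0$. By (12), $h_+$ and $h_-$ glue smoothly along $B_j$. Moreover $B_j$ is totally geodesic for $g_Q$, and the conformal factor of $h_-$ increases in the outward direction. So $B_j$ is a convex boundary of $(Q,h_-)$.

Take one copy of $(Q,h_+)$. For each $j$, glue to it a *separate* copy of $(Q,h_-)$, along $B_j$ only. The result $N$ is simply connected by van Kampen's theorem. Its boundary consists of the unglued boundary components of the copies of $(Q,h_-)$, and these are convex.

Proposition 3 applies. Hence $N$ is flat and has no singular points. By (11), **$\vartheta$ is constant**.

### Step 6. Identifying the metric

The product $pq$ is now constant. At a fixed point we have $\mu=\nu$ and $d\mu=d\nu=0$, so $\Delta_g(\mu+\nu)=0$ there. By (8), $|F^+|=|F^-|$ at that point, which means that $\nabla K$ is degenerate. Thus no fixed point is isolated. It follows that $k\ge1$, so both $h_+$ and $h_-$ are flat.

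Let $y:(Q,h_+)\to\mathbb R^3$ be the local isometry, and write $h_-=w^{-2}h_+$ with $w=\coth^2(U/2)$. Flatness of both metrics gives $\nabla^2w=2a\,h_+$ and $|\nabla w|^2=4aw$ for a constant $a$. After a translation, $w=4|y|^2/\sigma^2$ for some $\sigma>0$.

The function $w\ge1$ is proper and equals $1$ exactly on $\partial Q$. So $y$ is a covering of $\{|y|\ge\sigma/2\}$, hence a diffeomorphism.

Put $x=|y|+\sigma^2/(4|y|)$ and $P=e^{2\vartheta}$. Then $\tanh U=\sigma/x$. Using (7), we find
$$\gamma=dx^2+(x^2-\sigma^2)g_{S^2},\qquad \lambda=\frac{P(x^2-\sigma^2)}{(\sigma+\varepsilon Px)(x+\varepsilon P\sigma)},\qquad d\theta=\pm\frac{\sigma(1-\varepsilon P^2)}{P}\,dA_{S^2}.$$

Smoothness of (1) at $x=\sigma$ forces $K$ to have period $4\pi/\lambda'(\sigma)=2\pi\sigma(1+\varepsilon P)^2/P$. The Euler number of the circle bundle is therefore
$$\pm\,2\,\frac{1-\varepsilon P}{1+\varepsilon P}.$$

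For $\varepsilon=0$ this is $\pm2$, and (1) is the Eguchi–Hanson metric. For $\varepsilon=1$, integrality leaves $P=1$, which is Schwarzschild, and $P=3^{\pm1}$, which is Taub-bolt. ∎

## 5. Proof of Theorem B

Assume $W^+\not\equiv0$. By Lemma 1 the universal cover is ALE, so we may take $M$ simply connected. Einstein metrics are real analytic, so $W^+$ has a repeated eigenvalue everywhere.

Derdziński's theorem [De, Proposition 5] then gives the following. The function $u=(24|W^+|^2)^{1/6}$ is nowhere zero, and $\hat g=u^2g$ is Kähler, compatibly with the orientation, with scalar curvature $\hat s=\pm u$. Let $J$ and $\omega$ be its complex structure and Kähler form. Since $|Rm|=O(r^{-6})$, we have $u=O(r^{-2})$.

### Step 1. The circle action

The existence of this action is due to Li [L1]. We give a direct proof.

The equation $Ric_g=0$ reads
$$\widehat{Ric}+2u^{-1}\hat\nabla^2u+\big(u^{-1}\hat\Delta u-3u^{-2}|\hat\nabla u|^2\big)\hat g=0 .$$
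Its trace at a maximum of $u$ shows that $\hat s=+u$. Hence
$$\hat\Delta u=-\frac{u^2}6+\frac{2|\hat\nabla u|^2}{u},\qquad\text{equivalently}\qquad \hat\Delta(u^{-1})=\frac16 .\tag{13}$$

The equation also shows that $\hat\nabla^2u$ is $J$-invariant. So $K=-J\hat\nabla u$ is a holomorphic Killing field of $\hat g$. It preserves $u$, so it is Killing for $g$ as well.

The $g$-dual of $K$ is $d^c(u^{-1})$. By (13), the self-dual part of $dd^c(u^{-1})$ is $\omega/12$, whose $g$-norm is $O(r^{-4})$. Thus $A_K$ is anti-self-dual. It is nonzero because $u$ is not constant. So $A_K=cI$, and $K$ is periodic by Lemma 2.

Write $K=\kappa X$, where $\kappa>0$ and $X$ generates an effective action of period $2\pi$. The moment map $H=-u/\kappa$ satisfies $\iota_X\omega=-dH$, and $\{H\le t\}$ is compact for $t<0$. The fixed set is compact, because $|K|$ grows linearly.

### Step 2. The weights determine the critical values

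At a fixed point $z$ let $w_1,w_2\in\mathbb Z$ be the weights of the action on $(T_zM,J)$. They are coprime. The $\hat g$-Hessian of $H$ at $z$ has eigenvalues $w_1,w_1,w_2,w_2$. So (13) gives
$$u(z)^2=12\kappa\,(w_1+w_2).\tag{14}$$
In particular $w_1+w_2>0$, and this sum strictly decreases as the critical value of $H$ increases.

The function $H$ is Morse–Bott with even indices. Components of its sublevel sets therefore never merge, and $H$ has exactly one critical component of index zero. By (14) it has no local maximum, and any fixed surface has weights $(1,0)$ and index zero. Every other fixed point is thus a *saddle*, with weights $(n,-m)$ where $n>m\ge1$.

Suppose the minimum is a surface. Then (14) would give $0<n-m<1$ at any saddle, so there are no saddles. By the gradient flow, the action is free off the surface, and $M$ retracts onto the surface, which is therefore a sphere. By Theorem A, $M$ is a multi-Eguchi–Hanson space with $b_2=1$. So it is Eguchi–Hanson, with reversed orientation because $W^+\not\equiv0$.

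It remains to exclude an isolated minimum $z_0$. Let its weights be $1\le a\le b$, and put $s=a+b$.

### Step 3. Constraints on the saddles

We use isotropy spheres as in [Ka].

**Lemma 4.** *Every saddle has $n\le s$ and $n\equiv s\pmod m$. If $m\ge2$, then $m\in\{a,b\}$, and no other saddle has the same $m$.*

*Proof.* If $m=1$, then (14) gives $n-1<s$, as required.

Let $m\ge2$. The component $C$ of the $\mathbb Z_m$-fixed set through the saddle is a properly embedded invariant complex curve. The function $H|_C$ has compact sublevel sets, critical points of index $0$ or $2$ only, and a local maximum at the saddle. So $C$ is a sphere with exactly one other fixed point $z'$, at a lower level.

The weights at $z'$ are $(m,w)$ for some $w$. The normal representation of $\mathbb Z_m$ is constant along $C$, so $w\equiv n\pmod m$. By (14), $n-m<m+w$. The congruence improves this to $n\le m+w$.

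Since $n>m$, we get $w>0$. Hence $z'=z_0$ and $\{m,w\}=\{a,b\}$. Finally, $C$ is the component of the $\mathbb Z_m$-fixed set through $z_0$, so $m$ determines the saddle. ∎

### Step 4. Localization

We use the Duistermaat–Heckman argument [DH]. Let $\theta=X^\flat/|X|^2$ away from the fixed points. The forms $d\theta$ and $\omega-d(H\theta)$ are closed and are annihilated by $\iota_X$. Their product is a four-form annihilated by $\iota_X$, so it vanishes. Therefore
$$\Xi=\theta\wedge\big(\omega-d(H\theta)\big)=\theta\wedge\omega-H\,\theta\wedge d\theta$$
is closed.

At infinity, measured with $g$,
$$|\theta|=O(r^{-1}),\qquad|d\theta|=O(r^{-2}),\qquad H=O(r^{-2}),\qquad|\omega|=O(r^{-4}).$$
So the integral of $\Xi$ over large spheres tends to zero. Over small spheres about a fixed point $z$ it tends to $-4\pi^2H(z)/(w_1w_2)$.

Stokes' theorem gives $\sum_zu(z)/(w_1w_2)=0$. By (14), this says
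$$\sum_{\text{saddles}}T(m,n)=1,\qquad\text{where}\quad T(m,n)=\frac{ab}{mn}\sqrt{\frac{n-m}{s}} .\tag{15}$$

### Step 5. Equation (15) has no solution

*Each square root in (15) is rational.* Otherwise some Galois automorphism would change the sign of at least one positive term and fix the others. This would strictly decrease the sum, which equals the rational number $1$.

If $a=b=1$, then Lemma 4 forces $(m,n)=(1,2)$ for every saddle, and $\sqrt{1/2}$ is irrational. So $a<b$.

Consider a saddle with $m=1$. The function $\sqrt{n-1}/n$ decreases for $n\ge2$, and $n\le s$. Hence
$$T(1,n)^2\ge\frac{(ab)^2(s-1)}{s^3}.$$

* If $a\ge2$, then $ab\ge s+1$. So $T(1,n)>1$, and no such saddle exists.
* If $a=1$, then $T(1,n)\ge(b/s)^{3/2}\ge(2/3)^{3/2}>1/2$. So at most one such saddle exists.

In both cases Lemma 4 now shows that there is at most one saddle with $m=a$, at most one with $m=b$, and no other.

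If $m=b$, Lemma 4 forces $n=s$, and then $T=(a/s)^{3/2}<1$. So the saddle with $m=a$ must exist. Call its weights $(n,-a)$. Two cases remain.

**There is one saddle.** Then (15) says $b^2(n-a)=n^2(a+b)$, that is,
$$bn(b-n)=a(b^2+n^2).$$
Write $b=db'$ and $n=dn'$ with $b',n'$ coprime. Then
$$d\,b'n'(b'-n')=a(b'^2+n'^2).$$
The number $b'$ is coprime to both factors on the right, so $b'=1$. The left side is then nonpositive, a contradiction.

**There are two saddles.** Now $a/s$ and $(n-a)/s$ are rational squares, and $\gcd(a,s)=1$. So $a=\alpha^2$, $s=\beta^2$ and $n-a=e^2$ for positive integers $\alpha,\beta,e$, with $\alpha$ and $\beta$ coprime. Equation (15) becomes
$$n(\beta^3-\alpha^3)=b\,e\,\beta^2 .$$
Hence $s=\beta^2$ divides $n$. Since $n\le s$, we get $n=s$. But then the left side of (15) is
$$(a/s)^{3/2}+(b/s)^{3/2}<a/s+b/s=1,$$
a contradiction. This proves Theorem B. ∎

*Proof of Corollary C.* If the volume growth is not Euclidean, the statement is Li's theorem [L2]. Otherwise $M$ is ALE. By [AG], $W^+$ has a repeated eigenvalue, and the fundamental form spans its simple eigenspace.

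By Theorem B the universal cover is reversed Eguchi–Hanson, and the lifted complex structure is $\pm J$. A deck transformation acts holomorphically on the sphere where $u$ is maximal, so it has a fixed point. Hence the covering is trivial. ∎

## 6. Proof of Proposition D

Let $\omega$ be the fundamental form, and let $\rho^*$ be its image under the curvature operator. Primes and double primes denote $J$-invariant and $J$-anti-invariant parts.

The pointwise form of Sekigawa's identity [ADM], as stated in [Gh, §4], gives for Ricci-flat metrics
$$8\,\delta\langle\rho^*,\nabla\omega\rangle-\delta d|\nabla\omega|^2\ \ge\ 4|(\rho^*)''|^2+|(\nabla^*\nabla\omega)'|^2 .$$
Only $(\rho^*)''$ pairs with $\nabla\omega$. Also $\langle\nabla^*\nabla\omega,\omega\rangle=|\nabla\omega|^2$ and $|\omega|^2=2$. So the right side is at least $G/2$, where $G=|(\rho^*)''|^2+|\nabla\omega|^4$.

Take a cutoff $\eta$ equal to $1$ on $B_\ell$ and supported in $B_{2\ell}$, with $|\nabla\eta|^2+|\Delta\eta|\le C\ell^{-2}$ [CC]. Put $I_\ell=\int_{B_{2\ell}\setminus B_\ell}\eta^4G$. Integration by parts, Hölder's inequality and Bishop's bound $\operatorname{vol}B_{2\ell}\le C\ell^4$ give
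$$\int\eta^4G\ \le\ C\int_{B_{2\ell}\setminus B_\ell}\big(\ell^{-1}\eta^3G^{3/4}+\ell^{-2}\eta^2G^{1/2}\big)\ \le\ C\big(I_\ell^{3/4}+I_\ell^{1/2}\big).$$
Since $I_\ell\le\int\eta^4G$, this first shows that $G\in L^1$. Then $I_\ell\to0$, so $G\equiv0$ and $\nabla\omega=0$. ∎
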